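\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amsthm}
\usepackage{float}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\disc}{\mathbb{D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\ovr}{\overline}

\title{Exploiting repeated critical points in Smale's mean value problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Smale's mean value problem asks for the least $K$ such that every nonlinear polynomial $P$ with $P(0)=0$ and $P'(0)=1$ has a critical point $c$ with $|P(c)|\le K|c|$. In 1981 Smale proved that $K=4$ works and suggested that $K=1$ might. We show that the constant $4$ cannot be lowered, even for real polynomials. Instead of searching among polynomials, we specify a limiting configuration in which critical points of very high multiplicity approach the boundary of a disc and an explicit product sends all their limits to a single point. The resulting functions are not polynomials, but we give a procedure that converts them into polynomials with an arbitrarily small loss. The same method shows that Ng's constant $2$ for odd polynomials is sharp, and that the best constant under $k$-fold rotational symmetry is $4^{1/k}$.
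\end{abstract}

\section{Introduction}\label{sec:intro}

Many extremal problems for polynomials place a constraint on every root of an auxiliary polynomial. When the degree is unrestricted, the supremum in such a problem is often approached only along sequences that degenerate, and small examples can be a poor guide to it. In their work on the Belgian chocolate problem, Charles and Boston \cite{CB} responded to this difficulty by constructing the degenerate object first. They prescribe roots of high multiplicity on the boundary of the permitted region, read off a limiting value, and then contract the disc slightly to obtain feasible polynomials. In this paper we also use roots of high multiplicity, as one ingredient, to determine the best constant in Smale's mean value inequality.

The inequality arose in Smale's analysis of Newton's method \cite{Smale81}, and the question of its best constant appears in the addenda to his list of problems for the twenty-first century \cite{Smale00}. A \emph{critical point} of $P$ is a root of $P'$.

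\medskip
\noindent{\bf Smale's mean value problem:} Find the least $K$ with the following property. For every complex polynomial $P$ of degree at least $2$ and every $z$ with $P'(z)\ne0$, some critical point $c$ of $P$ satisfies
\[
\left|\frac{P(z)-P(c)}{z-c}\right|\le K\,|P'(z)|.
\]

Affine changes of variable reduce us to $z=0$, $P(0)=0$ and $P'(0)=1$. We call such a polynomial \emph{normalized}. Fixing the degree gives an optimization problem for each $d\ge 2$.

\medskip
\noindent{\bf Smale's mean value problem} (optimization version):
\begin{equation}\label{opt}
\begin{aligned}
&\text{maximize} && S(P):=\min_{P'(c)=0}\left|\frac{P(c)}{c}\right|\\
&\text{subject to} && P(0)=0,\quad P'(0)=1,\quad \deg P=d.
\end{aligned}
\end{equation}
We write $K_d$ for the supremum in (\ref{opt}). The constant we seek is $K^*=\sup_d K_d$.

Smale \cite{Smale81} proved that $1-1/d\le K_d\le4$ and asked whether $4$ can be replaced by $1$, or even by $1-1/d$. The latter bound holds for $d\le4$ and for several special classes of polynomials; see Tischler \cite{Tischler}. In 2002, Beardon, Minda and Ng \cite{BMN} proved $K_d\le4^{(d-2)/(d-1)}$. Conte, Fujikawa and Lakic \cite{CFL} obtained $K_d\le 4(d-1)/(d+1)$, and Fujikawa and Sugawa \cite{FS} refined both estimates. In 2007, Crane \cite{Crane} showed that $K_d<4-2.263/\sqrt d$ for $d\ge8$. Each of these bounds tends to $4$. For odd polynomials, Ng \cite{Ng} proved $S(P)\le2$.

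The closest earlier work is the 2026 paper of Jatar and Ng \cite{JN}. They identify $K^*$ with an extremal constant for pairs consisting of a univalent function and a finite Blaschke product. They recover the bound $4$ in that setting and leave the value of the constant open. We also understand that counterexamples to the value $1$ were announced in 2026. We have not examined them, and we claim no priority for the inequality $K^*>1$.

We prove that $K_d\to4$, so that $K^*=4$. Thus Smale's original inequality is sharp. The proof has two parts. The first passes from holomorphic functions on a bounded domain to polynomials. It is a statement of the same kind as the reformulation in \cite{JN}, and we do not claim the principle as new, although we prove from scratch the version that we need. The second part, which is our main contribution, is an explicit family of such functions whose values tend to $4$. Only classical complex analysis is required, and we state the facts that we use.

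\section{Motivation for our approach}\label{sec:motivation}

This section is informal, and none of the proofs depend on it.

Smale's argument considers the branch $g$ of $P^{-1}$ with $g(0)=0$ on the largest disc where it is holomorphic. After scaling, this is the unit disc. Its boundary contains a critical value $P(c)$ for which $c$ is omitted by $g$, and Koebe's theorem gives $|c|\ge1/4$. For $S(P)$ to be close to $4$, the function $g$ must therefore be close to a Koebe function, which maps the disc onto the plane minus a ray.

A Koebe function has no univalent continuation across any arc of the circle, so we expect $g$ to have branch points all around the circle. Each of them must be sent by $g$ to a point of modulus about $1/4$. This looks impossible, since a Koebe function has modulus $1/4$ at just one point of the circle.

However, closeness on compact subsets of the disc does not control finitely many boundary values. We can open the omitted ray very slightly and run thin channels beside it, one from each branch point to the tip of the ray. Thin channels of this kind are familiar from the method of exposing boundary points of Forstneri\v c and Wold \cite{FW}. In our situation they are given by a product formula of Schwarz--Christoffel type.

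A channel helps only if the critical point lies near its far end, which in the disc means extremely close to the circle. Here we follow \cite{CB} and use repeated roots. We fix the number of distinct critical points and let their multiplicity grow. This drives them to the circle while the critical values stay essentially fixed.

\section{Main results}\label{sec:main}

\subsection{Preliminaries}

Let $\disc$ denote the open unit disc. A function is \emph{univalent} if it is holomorphic and injective. Fix $k\ge1$ and put $\omega=e^{2\pi i/k}$. A set is \emph{$k$-symmetric} if it is invariant under $z\mapsto\omega z$ and $z\mapsto\bar z$. A function $f$ on such a set is \emph{$k$-symmetric} if $f(\omega z)=\omega f(z)$ and $f(\bar z)=\ovr{f(z)}$. The $1$-symmetric polynomials are the real ones, and the $2$-symmetric polynomials are the real odd ones. A reader interested only in Smale's problem may take $k=1$ throughout.

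If $\Omega$ is a bounded, simply connected, $k$-symmetric domain containing $0$, then the Riemann map $\theta:\disc\to\Omega$ with $\theta(0)=0$ and $\theta'(0)>0$ is $k$-symmetric, by uniqueness. The following facts can be found in \cite[Chapter 2]{Duren}.

\begin{lemma}\label{lem:univ}
Let $g$ be univalent on $\disc$ with $g(0)=0$ and $g'(0)>0$.
\begin{enumerate}
\item[(a)] We have $|g(\zeta)|\le g'(0)|\zeta|/(1-|\zeta|)^2$.
\item[(b)] If $g(\omega\zeta)=\omega g(\zeta)$, then every value $c$ omitted by $g$ satisfies $|c|\ge4^{-1/k}g'(0)$.
\item[(c)] The root transform $\zeta\,\big(g(\zeta^k)/\zeta^k\big)^{1/k}$ is univalent on $\disc$.
\end{enumerate}
Moreover, a holomorphic function on a convex domain whose derivative has positive real part is univalent.
\end{lemma}

Part (b) is Koebe's one-quarter theorem applied to the univalent function $\chi$ defined by $\chi(\zeta^k)=g(\zeta)^k$, which omits $c^k$. The last assertion is the Noshiro--Warschawski criterion. We also need two facts about lemniscates.

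\begin{lemma}\label{lem:level}
Let $h$ be a nonconstant polynomial and let $t>0$. Each component of $\{|h|<t\}$ is simply connected and contains a root of $h$. The set $\{|h|<t\}$ is connected if and only if it contains every critical point of $h$.
\end{lemma}

\begin{proof}
Each component $U$ is simply connected by the maximum principle, and $h$ maps it properly onto the disc of radius $t$, with some degree $d_U\ge1$. By the Riemann--Hurwitz formula, $U$ contains $d_U-1$ critical points, counted with multiplicity. The degrees $d_U$ sum to $\deg h$, while $h$ has $\deg h-1$ critical points in all.
\end{proof}

\begin{lemma}[Hilbert's lemniscate theorem]\label{lem:hilbert}
Let $Y$ be the closure of a Jordan domain and let $V$ be an open set containing $Y$. There is a nonconstant polynomial $h$, with all its roots in $Y$, such that $|h|<1$ on $Y$ and $|h|>1$ outside $V$.
\end{lemma}

One can take for $h$ a constant multiple of a Fekete polynomial of $Y$ of large degree, whose roots lie in $Y$ by definition; see \cite[Section 5.5]{Ransford}.

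\subsection{Quasi-admissible and admissible $K$}

We adapt the terminology of \cite{CB}.

\begin{definition}
A number $K>0$ is \emph{admissible} if some normalized polynomial $P$ of degree at least $2$ satisfies $S(P)>K$.
\end{definition}

\begin{definition}\label{def:quasi}
A number $K>0$ is \emph{quasi-admissible} if there are a bounded simply connected domain $\Omega$ containing $0$ and a holomorphic function $f$ on $\Omega$, with $f(0)=0$ and $f'(0)=1$, such that
\begin{enumerate}
\item[(i)] $|f(c)/c|\ge K$ at every critical point $c$ of $f$ in $\Omega$, and
\item[(ii)] $\liminf_{z\to\partial\Omega}|f(z)/z|\ge K$.
\end{enumerate}
We call the pair $(\Omega,f)$ $k$-symmetric if both $\Omega$ and $f$ are.
\end{definition}

Condition (ii) treats every boundary point as if it were a critical point. The next theorem shows that nothing more is required. Its proof is given in Section \ref{sec:approx}.

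\begin{theorem}\label{thm:transfer}
If $K$ is quasi-admissible by a $k$-symmetric pair, then every $\hat K\in(0,K)$ is admissible by a $k$-symmetric polynomial.
\end{theorem}

It then remains to find large quasi-admissible values, which we do in Section \ref{sec:spec}.

\begin{theorem}\label{thm:quasi}
Every $K\in(0,4^{1/k})$ is quasi-admissible by a $k$-symmetric pair.
\end{theorem}

In Section \ref{sec:opt} we combine these statements to obtain our main theorem and its symmetric version.

\begin{theorem}\label{thm:main}
For every $K<4$ and every sufficiently large $d$, there is a real normalized polynomial $P$ of degree $d$ such that $|P(c)|>K|c|$ at all of its critical points. Consequently $\lim_{d\to\infty}K_d=K^*=4$.
\end{theorem}

\begin{theorem}\label{thm:sym}
Let $k\ge1$. Every normalized polynomial of degree at least $2$ with $P(\omega z)=\omega P(z)$ satisfies $S(P)\le4^{1/k}$. For every $K<4^{1/k}$ and every sufficiently large $d\equiv1\pmod k$, some normalized $k$-symmetric polynomial of degree $d$ satisfies $S(P)>K$.
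\end{theorem}

The upper bound here is Smale's for $k=1$ and Ng's for $k=2$. What is new is its sharpness.

\section{Two basic examples}\label{sec:examples}

The simplest pair is $f(z)=z$ on a disc centered at $0$. It has no critical points and $|f(z)/z|=1$, so $K=1$ is quasi-admissible. We will see in Example \ref{ex:classical} that this pair accounts for the classical lower bound $1-1/d$.

Our second example has repeated critical points. For integers $\nu\ge2$ and $m\ge1$, let
\begin{equation}\label{Fdef}
F(z)=\int_0^z\left(1-\frac{t^\nu}{m}\right)^m dt.
\end{equation}
This polynomial is normalized and $\nu$-symmetric. Its critical points are $m^{1/\nu}\xi$ with $\xi^\nu=1$, and each has multiplicity $m$. The critical values are $v\xi$, where $v=F(m^{1/\nu})$. Bernoulli's inequality and the estimate $1-x\le e^{-x}$ give
\begin{equation}\label{vbounds}
\frac{\nu}{\nu+1}=\int_0^1(1-t^\nu)\,dt\le v\le\int_0^\infty e^{-t^\nu}dt=\Gamma(1+1/\nu)\le1.
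\end{equation}
As a candidate for (\ref{opt}), $F$ is poor, since $S(F)\le m^{-1/\nu}$. Its merit is that the critical points run off to infinity as $m$ grows while the critical values stay near the unit circle. The next lemma transplants this behavior to the disc. For $R>1$, define
\begin{equation}\label{lambda}
\lambda(\nu,R)=4^{1/\nu}\big((\nu+1)R\big)^{1/(\nu+1)}.
\end{equation}
This number does not depend on $m$, and it tends to $1$ as $\nu\to\infty$ with $R$ fixed.

\begin{lemma}\label{lem:G}
Fix $\nu\ge2$ and $R>1$. For each $m\ge1$ there are a number $r_m\in(0,1)$ and a $\nu$-symmetric holomorphic function $G_m$ on $\disc$ with the following properties.
\begin{enumerate}
\item[(a)] $G_m(0)=0$ and $0<G_m'(0)\le\lambda(\nu,R)$.
\item[(b)] $|G_m(\zeta)|\to R$ as $|\zeta|\to1$.
\item[(c)] The critical points of $G_m$ are the points $r_m\xi$ with $\xi^\nu=1$, and $|G_m(r_m\xi)|\ge\nu/(\nu+1)$.
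\item[(d)] $r_m\to1$ as $m\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U=\{|F|<R\}$. By (\ref{vbounds}), $U$ contains every critical point of $F$. By Lemma \ref{lem:level} it is a simply connected domain, and it is bounded and $\nu$-symmetric. Let $\psi:\disc\to U$ be the Riemann map with $\psi(0)=0$ and $\psi'(0)>0$, and put $G_m=F\circ\psi$. This function is $\nu$-symmetric. It maps $\disc$ properly onto the disc of radius $R$, which gives (b).

Since $\psi$ is injective and commutes with conjugation, it is real exactly on $(-1,1)$, and it is increasing there. Hence $m^{1/\nu}=\psi(r_m)$ for some $r_m\in(0,1)$. Part (c) follows from the symmetry of $\psi$ and (\ref{vbounds}).

Let $\rho=((\nu+1)R)^{1/(\nu+1)}$. Then
\[
\big|F(\rho e^{i\pi/\nu})\big|=\int_0^\rho\left(1+\frac{t^\nu}{m}\right)^m dt\ge\int_0^\rho t^\nu\,dt=R,
\]
so $\psi$ omits a point of modulus $\rho$. Lemma \ref{lem:univ}(b), with $\nu$ in place of $k$, gives $G_m'(0)=\psi'(0)\le4^{1/\nu}\rho$. This is (a). Finally, Lemma \ref{lem:univ}(a) gives
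\[
m^{1/\nu}=\psi(r_m)\le\frac{\lambda(\nu,R)}{(1-r_m)^2},
\]
which proves (d).
\end{proof}

Note that $G_m/R$ is a finite Blaschke product. In the limit $m\to\infty$ its critical points lie on the unit circle, at the $\nu$-th roots of unity.

\section{Algebraic specification}\label{sec:spec}

We now choose a change of variable that sends all of these limiting critical points to one place. We do this by prescribing them as the zeros of a product. For $0<\eta\le1/2$ and odd $n\ge3$, define on $\disc$
\begin{gather}
\Phi(\zeta)=\frac{(1-\zeta)^{2-2\eta}\,(1-\zeta^n)^{\eta/n}}{(1+\zeta)^{2-\eta}},\label{Phi}\\
\varphi(\zeta)=t_\eta\,\frac{1-\Phi(\zeta)}{1+\eta\Phi(\zeta)},\qquad t_\eta=\frac{1+\eta}{4-3\eta},\label{phi}
\end{gather}
using principal powers. Setting $\eta=0$ in these formulas gives the Koebe function $\zeta/(1+\zeta)^2$. The factor $(1-\zeta^n)^{\eta/n}$ creates the channels described in Section \ref{sec:motivation}, and the denominator $1+\eta\Phi$ keeps $\varphi$ bounded.

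\begin{lemma}\label{lem:phi}
The function $\varphi$ is univalent on $\disc$ and real on $(-1,1)$, with $\varphi(0)=0$ and $\varphi'(0)=1$. Moreover,
\begin{enumerate}
\item[(a)] $|\varphi|\le3/\eta^2$ on $\disc$, for every $n$, and
\item[(b)] $\varphi(r\xi)\to t_\eta$ as $r\to1^-$, for every $\xi$ with $\xi^n=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The substitution $w=(1-\zeta)/(1+\zeta)$ maps $\disc$ onto the half-plane $\re w>0$. Since $n$ is odd, no $n$-th root of unity $\xi$ equals $-1$. Each $w_\xi=(1-\xi)/(1+\xi)$ is therefore a finite point of the imaginary axis, and
\[
\frac{w-w_\xi}{1-w_\xi}=\frac{1-\bar\xi\zeta}{1+\zeta}.
\]
The product of the numerators $1-\bar\xi\zeta$ over all $\xi$ is $1-\zeta^n$. It follows that $\Phi=e^{\sigma(w)}$, where
\[
\sigma(w)=(2-2\eta)\Log w+\frac\eta n\sum_{\xi^n=1}\Log(w-w_\xi)-\frac\eta n\sum_{\xi^n=1}\Log(1-w_\xi).
\]
The last sum is real, because the set of points $w_\xi$ is invariant under conjugation. The remaining logarithms have imaginary parts in $(-\pi/2,\pi/2)$, and their weights are positive with total $2-\eta$. Thus
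\begin{equation}\label{sector}
|\im\sigma|<\pi-\frac{\pi\eta}{2}.
\end{equation}
Every term of
\[
\sigma'(w)=\frac{2-2\eta}{w}+\frac\eta n\sum_{\xi^n=1}\frac1{w-w_\xi}
\]
has positive real part, so $\sigma$ is univalent by Lemma \ref{lem:univ}. The exponential is injective on the strip (\ref{sector}), so $\Phi$ is univalent as well.

By (\ref{sector}), $\eta\Phi$ takes its values in the sector $|\arg u|<\pi-\pi\eta/2$. The distance from $-1$ to this sector is $\sin(\pi\eta/2)\ge\eta$, so $|1+\eta\Phi|\ge\eta$. Hence $\varphi$, a M\"obius transform of $\Phi$, is holomorphic and univalent. Since $t_\eta<1$,
\[
|\varphi|\le\left|-\frac1\eta+\frac{1+1/\eta}{1+\eta\Phi}\right|\le\frac2\eta+\frac1{\eta^2}\le\frac3{\eta^2}.
\]
This proves (a).

From (\ref{Phi}), $\Phi$ is real on $(-1,1)$, with $\Phi(0)=1$ and $\Phi'(0)=-(2-2\eta)-(2-\eta)=-(4-3\eta)$. Therefore $\varphi(0)=0$ and $\varphi'(0)=t_\eta(4-3\eta)/(1+\eta)=1$. Finally, $\Phi(r\xi)\to0$ as $r\to1^-$ whenever $\xi^n=1$, which gives (b).
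\end{proof}

It is essential that the bound in (a) does not involve $n$. This lets us choose $R$ before $n$, and then make $\lambda$ close to $1$. Given $k$, $\eta$ and $n$, we set
\begin{equation}\label{kappa}
\nu=kn,\qquad R=\frac{12}{\eta^2},\qquad\lambda=\lambda(\nu,R),\qquad
\kappa_k(\eta,n)=\frac{\nu}{\nu+1}\cdot\frac{t_\eta^{-1/k}}{\lambda}.
\end{equation}
We call $[\eta,n]$ a \emph{configuration} and $\kappa_k(\eta,n)$ its \emph{limiting value}.

\begin{theorem}\label{thm:config}
Every $K\in(0,\kappa_k(\eta,n))$ is quasi-admissible by a $k$-symmetric pair.
\end{theorem}

\begin{proof}
Let $\varphi_k$ be the root transform of $\varphi$ from Lemma \ref{lem:univ}(c), so that $\varphi_1=\varphi$. It is univalent and $k$-symmetric, with $\varphi_k'(0)=1$ and
\[
|\varphi_k(\zeta)|=|\varphi(\zeta^k)|^{1/k}\le3/\eta^2.
\]
Take $G_m$ from Lemma \ref{lem:G}, with $\nu$ and $R$ as in (\ref{kappa}), and define
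\[
\Omega=\varphi_k(\disc),\qquad f_m=\frac{G_m\circ\varphi_k^{-1}}{G_m'(0)}.
\]
The domain $\Omega$ is bounded and simply connected, and $f_m(0)=0$, $f_m'(0)=1$. Since $k$ divides $\nu$, the pair $(\Omega,f_m)$ is $k$-symmetric.

The critical points of $f_m$ are $c=\varphi_k(r_m\xi)$ with $\xi^\nu=1$. By Lemma \ref{lem:G}(a) and (c),
\[
\left|\frac{f_m(c)}{c}\right|\ge\frac{\nu}{\nu+1}\cdot\frac{1}{\lambda\,|\varphi(r_m^k\xi^k)|^{1/k}}.
\]
Here $\xi^k$ is an $n$-th root of unity. By Lemmas \ref{lem:G}(d) and \ref{lem:phi}(b), the right side tends to $\kappa_k(\eta,n)$ as $m\to\infty$, for each of the $\nu$ choices of $\xi$. So condition (i) of Definition \ref{def:quasi} holds once $m$ is large.

As $z\to\partial\Omega$ we have $|\varphi_k^{-1}(z)|\to1$. By Lemma \ref{lem:G}(a) and (b), for every $m$,
\[
\liminf_{z\to\partial\Omega}\left|\frac{f_m(z)}{z}\right|\ge\frac{R}{\lambda\cdot3/\eta^2}=\frac4\lambda>\kappa_k(\eta,n),
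\]
where the last inequality uses $t_\eta>1/4$. This is condition (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quasi}]
Let $K<4^{1/k}$. Since $t_\eta\to1/4$ as $\eta\to0$, we can fix $\eta$ with $t_\eta^{-1/k}>K$. This fixes $R$. As $n\to\infty$ through odd integers, $\lambda\to1$ and $\nu/(\nu+1)\to1$, so $\kappa_k(\eta,n)>K$ for some $n$. Now apply Theorem \ref{thm:config}.
\end{proof}

The table lists some limiting values for $k=1$. It is included only as an illustration of (\ref{kappa}).

\begin{table}[H]
\centering
\begin{tabular}{|c|c|c|}
\hline
Configuration $[\eta,n]$ & $R$ & $\kappa_1(\eta,n)$\\
\hline
$[1/2,\ 101]$ & $48$ & $1.49$\\
\hline
$[1/10,\ 1001]$ & $1200$ & $3.30$\\
\hline
$[1/100,\ 10001]$ & $1.2\times10^5$ & $3.92$\\
\hline
$[1/1000,\ 100001]$ & $1.2\times10^7$ & $3.99$\\
\hline
\end{tabular}
\caption{Limiting values of four configurations, rounded down.}
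\end{table}

\section{Approximating quasi-admissible $K$ by admissible $K$}\label{sec:approx}

We now prove Theorem \ref{thm:transfer}. As in \cite{CB}, the first move is to contract the disc slightly. On the smaller domain, Runge's theorem approximates $f$ by a polynomial $p$. The difficulty is that $p$ may have critical points outside this domain, where we know nothing about its values. (For a different way to control critical points in Runge's theorem, see Bishop and Lazebnik \cite{BL}.) We multiply $p'$ by a factor whose roots lie along a lemniscate near the boundary. This hardly changes $p$ inside the lemniscate, and it makes the critical values outside very large.

\begin{lemma}\label{lem:factor}
Let $p$ and $H$ be nonconstant polynomials such that $\{|H|<1\}$ is connected and contains $0$. Put
\[
I_N(z)=\int_0^zp'(t)H(t)^N\,dt.
\]
As $N\to\infty$, we have $I_N\to0$ uniformly on $\{|H|\le1\}$, and $|I_N(z)|\to\infty$ at every point $z$ with $|H(z)|>1$.
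\end{lemma}

\begin{proof}
By Lemma \ref{lem:level}, there is $\rho\in(0,1)$ such that every critical value of $H$ has modulus less than $\rho$. On the domain $\{|H|<1\}$ we have $I_N'\to0$ locally uniformly and $I_N(0)=0$. Hence $I_N\to0$ locally uniformly there, and in particular uniformly on the compact set $\{|H|\le\rho\}$.

Suppose that $|H(z)|>\rho$, and put $u_0=\rho/|H(z)|$. The segment $\{uH(z):u_0\le u\le1\}$ contains no critical value of $H$. It therefore lifts to an analytic arc $\gamma$ with $\gamma(1)=z$ and $H(\gamma(u))=uH(z)$. We have $\gamma'(u)=H(z)/H'(\gamma(u))$ and $|H(\gamma(u_0))|=\rho$. Integrating along $\gamma$ gives
\begin{equation}\label{lift}
I_N(z)=I_N(\gamma(u_0))+H(z)^{N+1}\int_{u_0}^1a(u)\,u^N\,du,\qquad a(u)=\frac{p'(\gamma(u))}{H'(\gamma(u))}.
\end{equation}
The first term tends to $0$ uniformly in $z$.

If $|H(z)|\le1$, then $|a|\le C$, where $C$ is the maximum of $|p'/H'|$ on the compact set $\{\rho\le|H|\le1\}$. The second term of (\ref{lift}) then has modulus at most $C/(N+1)$. This proves the first claim.

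Now fix $z$ with $|H(z)|>1$. The function $a$ is analytic on $[u_0,1]$ and not identically zero. Hence
\[
a(u)=A(1-u)^j+O\big((1-u)^{j+1}\big)\qquad\text{on }[u_0,1]
\]
for some $A\ne0$ and some integer $j\ge0$. Since $\int_0^1(1-u)^ju^N\,du=j!\,N!/(N+j+1)!$, and the interval $[0,u_0]$ contributes only $O(u_0^N)$ to this integral,
\[
\int_{u_0}^1a(u)\,u^N\,du=\frac{A\,j!}{N^{j+1}}\,\big(1+o(1)\big).
\]
The factor $H(z)^{N+1}$ grows exponentially, so $|I_N(z)|\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Let $(\Omega,f)$ be a $k$-symmetric pair for $K$, and let $0<\hat K<K$. Write $f(z)=zq(z)$, where $q$ is holomorphic on $\Omega$ and $q(0)=1$.

\emph{Contracting the domain.} Let $\theta:\disc\to\Omega$ be the Riemann map with $\theta(0)=0$ and $\theta'(0)>0$. By condition (ii), there is $\rho_1\in(0,1)$ such that $|q(\theta(\zeta))|>\hat K$ for $\rho_1\le|\zeta|<1$. Choose $\rho_2\in(\rho_1,1)$ and put
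\[
Y=\theta(\{|\zeta|\le\rho_1\}),\qquad V=\theta(\{|\zeta|<\rho_2\}),\qquad Z=\theta(\{\rho_1\le|\zeta|\le\rho_2\}).
\]
These sets are $k$-symmetric. By the choice of $\rho_1$ and by condition (i),
\begin{equation}\label{open}
|q|>\hat K\ \text{ on }Z,\qquad \max\big(|f'|,\,|q|-\hat K\big)>0\ \text{ on }\ovr V.
\end{equation}

\emph{Choosing $p$.} By Runge's theorem, there are polynomials $q_j$ converging to $q$ locally uniformly on $\Omega$. Replace $q_j$ by the average of the $2k$ polynomials $q_j(\omega^lz)$ and $\ovr{q_j(\omega^l\bar z)}$, $0\le l<k$, and then divide by its value at $0$. Each of these $2k$ operations fixes $q$, so the convergence is preserved. We may thus assume that $q_j$ is a real polynomial in $z^k$ with $q_j(0)=1$.

We also have $(zq_j)'\to f'$ locally uniformly. The inequalities (\ref{open}) are strict and hold on compact sets, so they persist for large $j$. We obtain a normalized $k$-symmetric polynomial $p=zq_j$ such that
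\begin{equation}\label{pgood}
|p(z)/z|>\hat K\quad\text{for all }z\in Z\text{ and at all roots of }p'\text{ in }\ovr V.
\end{equation}

\emph{Choosing $H$.} Take $h$ from Lemma \ref{lem:hilbert} for the sets $Y$ and $V$, and let
\[
H(z)=\prod_{l=0}^{k-1}h(\omega^lz)\,\ovr{h(\omega^l\bar z)}.
\]
Then $H$ is a real polynomial in $z^k$. Since $Y$ and $V$ are $k$-symmetric, the roots of $H$ lie in $Y$, and we have $|H|<1$ on $Y$ and $|H|>1$ outside $V$. In particular,
\[
\{|H|\le1\}\subset V,\qquad\{|H|=1\}\subset Z,\qquad|H(0)|<1.
\]
Each component of $\{|H|<1\}$ contains a root of $H$, and hence contains the connected set $Y$. So there is only one component, and Lemma \ref{lem:factor} applies.

\emph{The polynomial.} For $N\ge1$ define
\begin{equation}\label{QN}
Q_N(z)=\frac{1}{1-H(0)^N}\int_0^zp'(t)\big(1-H(t)^N\big)\,dt=\frac{p(z)-I_N(z)}{1-H(0)^N}.
\end{equation}
This is a normalized $k$-symmetric polynomial of degree at least $2$. By Lemma \ref{lem:factor}, $Q_N\to p$ uniformly on $\{|H|\le1\}$, and $|Q_N|\to\infty$ at every other point. Each critical point $c$ of $Q_N$ is of one of three kinds.
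\begin{enumerate}
\item $H(c)^N=1$. Then $c$ lies on $\{|H|=1\}$. This is a compact subset of $Z$, it does not contain $0$, and it does not depend on $N$. By (\ref{pgood}) and uniform convergence, $|Q_N(z)/z|>\hat K$ on the whole of it for large $N$.
\item $p'(c)=0$ and $|H(c)|\le1$. There are finitely many such points, independent of $N$, and they lie in $V\setminus\{0\}$. At each of them $Q_N(c)\to p(c)$, so (\ref{pgood}) gives $|Q_N(c)/c|>\hat K$ for large $N$.
\item $p'(c)=0$ and $|H(c)|>1$. Again there are finitely many such points, independent of $N$. At each of them $|Q_N(c)/c|\to\infty$.
\end{enumerate}
Therefore $S(Q_N)>\hat K$ for all sufficiently large $N$.
\end{proof}

The construction can be summarized as follows.

\medskip
\noindent{\bf Input:} A $k$-symmetric pair $(\Omega,f)$ for $K$, and a number $\hat K\in(0,K)$.\\
\noindent{\bf Output:} A normalized $k$-symmetric polynomial $Q$ with $S(Q)>\hat K$.
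\begin{enumerate}
\item Contract $\Omega$ to obtain $Y\subset V$, and approximate $f$ by a polynomial $p$ satisfying (\ref{pgood}).
\item Choose $H$, with roots in $Y$, whose lemniscate $|H|=1$ runs between $Y$ and $\partial V$.
\item Increase $N$ until the polynomial (\ref{QN}) satisfies $S(Q_N)>\hat K$.
\end{enumerate}

\begin{example}\label{ex:classical}
Let $k=1$ and $f(z)=z$ on the disc $|z|<2$, so that $K=1$. We may use $p(z)=z$ and $H(z)=z$. Then
\[
Q_N(z)=z-\frac{z^{N+1}}{N+1}.
\]
Its critical points are the $N$-th roots of unity, and $S(Q_N)=1-1/d$ with $d=N+1$. The polynomials long conjectured to be extremal are thus the approximations to the simplest quasi-admissible value.
\end{example}

\section{Optimality of algebraic specification}\label{sec:opt}

It remains to see that no polynomial exceeds the supremum of our limiting values, and that this supremum is approached in every large degree. The first statement is Smale's argument \cite{Smale81}, with the symmetry exploited as in \cite{Ng}. We include it for completeness.

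\begin{lemma}\label{lem:upper}
If $P$ is normalized, $\deg P\ge2$ and $P(\omega z)=\omega P(z)$, then $S(P)\le4^{1/k}$.
\end{lemma}

\begin{proof}
Let $g$ be the local inverse of $P$ with $g(0)=0$, and let $r$ be its radius of convergence. On $|v|<r$ we have $P(g(v))=v$, so $g$ is univalent there, and $g(\omega v)=\omega g(v)$. If $r$ were infinite, $g$ would be linear, and so would $P$. Hence $r<\infty$, and $g$ has a singular point $v_0$ with $|v_0|=r$.

Since $P$ is proper, $g$ is bounded. Let $c$ be a limit point of $g(v)$ as $v\to v_0$, so that $P(c)=v_0$. If $P'(c)\ne0$, the local inverse of $P$ at $c$ would continue $g$ across $v_0$. So $c$ is a critical point. It is omitted by $g$, because $|P(c)|=r$. Lemma \ref{lem:univ}(b), applied to $g(r\zeta)$, gives $|c|\ge4^{-1/k}r=4^{-1/k}|P(c)|$.
\end{proof}

\begin{lemma}\label{lem:degree}
If $K$ is admissible by a $k$-symmetric polynomial of degree $d$, then it is admissible by one of degree $d+k$.
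\end{lemma}

\begin{proof}
Suppose $S(P)>K$. For $T>0$ let
\[
P_T(z)=\int_0^zP'(t)\left(1-\frac{t^k}{T^k}\right)dt.
\]
This polynomial is normalized and $k$-symmetric, of degree $d+k$. Its critical points are those of $P$ together with the points $\omega^lT$. At the former, $P_T\to P$ as $T\to\infty$. At the latter, if $b$ is the leading coefficient of $P'$,
\[
\left|\frac{P_T(\omega^lT)}{\omega^lT}\right|=T^{d-1}\left|\,b\int_0^1u^{d-1}(1-u^k)\,du+o(1)\right|\longrightarrow\infty,
\]
since $d\ge2$. So $S(P_T)>K$ for large $T$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:sym}]
The upper bound is Lemma \ref{lem:upper}. Given $0<K<4^{1/k}$, choose $K'$ with $K<K'<4^{1/k}$. By Theorem \ref{thm:quasi}, $K'$ is quasi-admissible by a $k$-symmetric pair. By Theorem \ref{thm:transfer}, $K$ is admissible by a $k$-symmetric polynomial, whose degree $d_0$ is necessarily congruent to $1$ modulo $k$. Lemma \ref{lem:degree} then supplies such a polynomial in each of the degrees $d_0+k,\ d_0+2k,\dots$. This proves Theorem \ref{thm:sym}, and Theorem \ref{thm:main} is the case $k=1$.
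\end{proof}

Theorem \ref{thm:main} explains why the bounds of \cite{BMN,CFL,FS,Crane} all tend to $4$, since every valid upper bound for $K_d$ that is at most $4$ must do so. Through the reformulation of Jatar and Ng \cite{JN}, it also shows that their constant for univalent Blaschke pairs equals $4$.

\section{Conclusion}

The best constant in Smale's mean value inequality is $4$, and under $k$-fold symmetry it is $4^{1/k}$. Our construction resembles the one that Charles and Boston gave for the Belgian chocolate problem. We specified a limiting configuration with repeated roots on the boundary, computed its value from explicit formulas, and perturbed it to polynomials afterwards. High multiplicity pushes the critical points to the unit circle without moving the critical values appreciably, and the product (\ref{Phi}) then gathers them near the point where Koebe's theorem is sharp.

Our argument does not determine $K_d$ for any individual $d$, and we have not estimated the degrees that it produces. Two natural questions remain. The first is the rate at which $4-K_d$ tends to zero, which by Crane's theorem is no faster than a constant times $d^{-1/2}$. The second is the least degree for which $K_d>1$.

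\end{document}
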